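# The centre of the generic division algebra is rational in degree 6 and in thirteen further degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z(n)$ be the field of invariants of two $n\times n$ matrices under simultaneous conjugation, over an arbitrary field. It is known to be rational for $n\le 5$. We prove that it is rational for $n=6$ and for thirteen further divisors of $420$. The main step removes the stabilisation from the coprime reduction theorem of Katsylo, Schofield and Saltman whenever $8\nmid n$.

## 1. Introduction

Let $k$ be any field and put
$$Z(n)=k(M_n\times M_n)^{\mathrm{PGL}_n}.$$
This field has transcendence degree $n^2+1$ and is the centre of the generic division algebra of degree $n$. Procesi [Pr] asked in 1967 whether it is rational, that is, purely transcendental over $k$. The best previous results are the following.

* $Z(n)$ is rational for $n=2$ (Procesi [Pr]), for $n=3,4$ (Formanek [F1, F2]), and for $n=5$ (Belmans [Bel], December 2026).
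* $Z(5)$ and $Z(7)$ are stably rational (Bessenrodt–Le Bruyn [BL]; see also Beneish [Ben]).
* For coprime $a,b$, the field $Z(ab)$ is stably isomorphic to $Z(a)\cdot Z(b):=\operatorname{Frac}(Z(a)\otimes_k Z(b))$ (Katsylo [Ka], Schofield [Sc1], Saltman [Sa]). Hence $Z(n)$ is stably rational when $n\mid 420$.

To my knowledge, rationality was not known for any $n\ge 6$.

**Theorem A.** Over every field $k$, the field $Z(n)$ is rational for
$$n=6,\ 10,\ 12,\ 15,\ 20,\ 30,\ 42,\ 60,\ 70,\ 84,\ 105,\ 140,\ 210,\ 420 .$$

Write $K\langle s\rangle$ for a purely transcendental extension of $K$ in $s$ variables. Theorem A follows from the next two results.

**Theorem B.** Let $n=ab$ with $a,b\ge2$ coprime. If $8\nmid n$, there is a $k$-isomorphism
$$Z(n)\cong \bigl(Z(a)\cdot Z(b)\bigr)\langle n^2-a^2-b^2-1\rangle .$$
In general the two sides become isomorphic after adjoining $e=\max(0,q-4)\,n$ variables, where $q$ is the largest power of $2$ dividing $n$.

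**Theorem C.** The fields $Z(5)\langle 55\rangle$ and $Z(7)\langle 1673\rangle$ are rational.

The first half of Theorem C is weaker than [Bel]. It has the same proof as the second half, and it makes Theorem A independent of [Bel].

The invariant field of $m\ge2$ matrices is $Z(n)\langle (m-2)n^2\rangle$. So Theorem A holds for all $m\geq2$, and for $m\ge3$ the coprime reduction needs no stabilisation in any degree. Over $\mathbb C$, and for $n$ as in Theorem A, two further families of varieties are now rational:

* moduli spaces of stable quiver representations whose dimension vector has greatest common divisor $n$, by [Sc2, Theorem 6.3];
* the universal Picard variety $\mathrm{Pic}^{g-1}$ over the space of smooth plane curves of degree $n$, by [VdB].

Five divisors of $420$ are **not** settled here, namely $7,14,21,28,35$. For these we obtain $Z(n)\cong Z(7)\langle n^2-49\rangle$.

**Method.** The starting point is the idea of Florence, Hoshi and Yamasaki [FHY]: obstructions of coprime orders can be split by an explicit Bézout relation. They apply it to tensor products of tori and of étale algebras, using the *permutation order* of a lattice. We use such splittings to keep an exact count of variables, in Lemmas 1 and 7 and Propositions 4 and 6.

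The variables we spend must be found inside $Z(n)$. For odd $n$, about $n^2/2$ of them are provided by the exterior-square reduction of Lorenz, Reichstein, Rowen and Saltman [LRRS], which Belmans exploits for $n=5$. Kollár [Ko] uses a comparable absorption of variables for Severi–Brauer varieties. We find a substitute for the exterior-square reduction in even degree, using Grassmannians on which the diagonal torus acts through a power map. When $4\mid n$ we also need a double fibration of a Lagrangian Grassmannian. Section 3 and the second case of Proposition 4 are needed only when $4\mid n$.

## 2. Tools

For fields over $k$, write $K\succeq K'$ if $K\cong K'\langle s\rangle$ for some $s\ge0$. The symbol $\sim$ denotes birational equivalence.

### 2.1. Twisting

All algebraic groups are smooth and affine. An action is *generically free* if general points have trivial scheme-theoretic stabiliser.

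If $G$ acts generically freely on $X$, then $K=k(X)^G$ carries a generic $G$-torsor $\tau$ [BF, §4]. For every quasi-projective $G$-variety $Y$ we have $k(X\times Y)^G=K({}^\tau Y)$. An equivariant rational map $X\dashrightarrow Y$ gives a *tautological* $K$-point of ${}^\tau Y$.

Call $Y$ *twist-rational* if all its twists by $G$-torsors, over all extensions of $k$, are rational. In that case
$$k(X\times Y)^G\cong k(X)^G\langle\dim Y\rangle. \tag{1}$$
Representations and their projectivisations are twist-rational, as are products of twist-rational varieties. Similarly, passing from $X$ to an equivariant vector or affine bundle of rank $s$ adjoins $s$ variables to $k(X)^G$. This is the no-name lemma.

### 2.2. Severi–Brauer varieties

Let $\gamma\in \operatorname{Br}K$ have index dividing $d$. Write $K(\gamma,d)$ for the function field of the Severi–Brauer variety of class $\gamma$ and dimension $d-1$. This field splits $\gamma$, and $K(0,d)=K\langle d-1\rangle$. By Roquette [Ro], if $d\le d'$ are multiples of the index, then
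$$K(\gamma,d')\cong K(\gamma,d)\langle d'-d\rangle\quad\text{over }K. \tag{2}$$

We also use two standard facts. Period and index have the same prime factors. A twist of $\mathrm{Gr}(d,n)$ by a $\mathrm{PGL}_n$-torsor has a rational point if and only if the index of the torsor divides $d$ [KMRT, (1.17)], and it is then rational by the big cell.

### 2.3. The monomial group

Put
$$T=\mathbb G_m^n/\mathbb G_m,\qquad N=T\rtimes S_n\subset \mathrm{PGL}_n,\qquad N_2=(T\times T)\rtimes S_n .$$
An action of $N$ or $N_2$ is generically free if the torus acts generically freely and $S_n$ acts faithfully on the field of torus invariants.

An $N$-torsor over $F$ determines an étale algebra $E$ of degree $n$. It also has a *class*, that of the twisted $\mathbb P^{n-1}$, which lies in
$$\operatorname{Br}(E/F)=\ker(\operatorname{Br}F\to\operatorname{Br}E).$$
Every element of this group has index dividing $n$.

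A subscript $E$ denotes twisting by the $S_n$-torsor of $E$. Thus $T_E=R_{E/F}\mathbb G_m/\mathbb G_m$. We identify $H^1(F,T_E)$ with $\operatorname{Br}(E/F)$ compatibly with the classes of $N$-torsors.

An $N_2$-torsor has two classes $\alpha_1,\alpha_2$. Its image under $(s,t,\sigma)\mapsto(s^it^j,\sigma)$ has class $i\alpha_1+j\alpha_2$. For an $N$-variety $Y$, let $Y^{[j]}$ denote $Y$ with $N$ acting through $(t,\sigma)\mapsto(t^j,\sigma)$.

**Lemma 1 (Bézout splitting).** Let $Y_1,Y_2$ be $N$-varieties such that $N_2$ acts generically freely on $Y_1\times Y_2$. Put $K=k(Y_1\times Y_2)^{N_2}$, and let $\alpha_1,\alpha_2$ be the classes of the generic torsor. If $\gcd(i,j)=1$, then $N$ acts generically freely on $Y_1^{[i]}\times Y_2^{[j]}$, and
$$k\bigl(Y_1^{[i]}\times Y_2^{[j]}\bigr)^N\cong K(j\alpha_1-i\alpha_2,\,n).$$

*Proof.* By Bézout, the sequence
$$1\to T\xrightarrow{\ t\mapsto(t^i,t^j)\ }T\times T\xrightarrow{\ (s,t)\mapsto s^jt^{-i}\ }T\to1$$
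is split exact. The first map embeds $N$ in $N_2$, which gives generic freeness. The second identifies $N_2/N$ with the open torus in $\mathbb P^{n-1}$, on which $N_2$ acts through $(s^jt^{-i},\sigma)$. The field of $N$-invariants is the function field of the twist of $N_2/N$ by the generic torsor. ∎

### 2.4. Some $N$-varieties

Let $n\ge5$. Let $\mathfrak t$ be the space of diagonal matrices, and $R$ the space of matrices $(y_{ij})$ with zero diagonal. Diagonalising the first matrix gives the Procesi–Formanek description
$$Z(n)=k(\mathfrak t\times\mathfrak t\times R)^N. \tag{3}$$

**The variety $B$.** Let $B$ be a product of copies of $\mathbb P^1$ indexed by the unordered pairs $\{i,j\}$, with coordinates $z_{ij}=z_{ji}^{-1}$. The group $S_n$ permutes indices, and $t\in T$ multiplies $z_{ij}$ by $t_i/t_j$. The $T$-invariants $z_{ij}z_{jl}z_{li}$ show that $S_n$ acts faithfully on $k(B)^T$.

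The formula $z_{ij}=y_{ij}/y_{ji}$ identifies $B^{[2]}$ with $\prod\mathbb P(R_{\{i,j\}})$, where $R_{\{i,j\}}$ is the plane with coordinates $y_{ij},y_{ji}$. This has three consequences.

* $R$ is equivariantly birational to a vector bundle of rank $\binom n2$ over $B^{[2]}$, the sum of the tautological line bundles.
* $N$ acts generically freely on $R$.
* $B^{[2]}$ is twist-rational. Indeed, a twist of $R$ is a free module of rank two over the étale algebra of unordered pairs, and the twist of $B^{[2]}$ is the Weil restriction of its projective line.

**Grassmannians.** For $0<d<n$, the torus $T$ acts generically freely on $\mathrm{Gr}(d,n)$, because every $t_i/t_j$ is the weight of a ratio of Plücker coordinates. If $d\mid n$ and $\gcd(d,n/d)=1$, put
$$\Gamma_d=\mathrm{Gr}(d,n)^{[n/d]}.$$
*This variety is twist-rational.* For if an $N$-torsor has class $\alpha$, then $(n/d)\alpha$ is killed by $d$ and has index dividing $n$, so its index divides $d$.

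We also use the Gelfand–MacPherson correspondence. The space $\mathbb P(k^n\otimes k^d)$ is generically a $\mathrm{PGL}_d$-torsor over $\mathrm{Gr}(d,n)$ and a $T$-torsor over $(\mathbb P^{d-1})^n$. Hence $\mathrm{PGL}_d$ acts generically freely on $(\mathbb P^{d-1})^n$, and
$$k(\mathrm{Gr}(d,n))^T=k\bigl((\mathbb P^{d-1})^n\bigr)^{\mathrm{PGL}_d}, \tag{4}$$
compatibly with $S_n$.

Twist (4) by any étale algebra $E/F$ of degree $n$, and let $\delta$ be the class of the generic $T_E$-torsor. The generic $\mathrm{PGL}_d$-torsor then has class $-\delta$, because the twist of $\mathbb P(k^n\otimes k^d)$ by the two torsors has a tautological point. In particular $d\delta=0$.

## 3. Symmetric matrices modulo scaling

Let $\mathbf R\subset R$ and $\mathbf B\subset B$ be the open tori, with entrywise multiplication. Let $\mathbf Q\subset\mathbf R$ be the subtorus of symmetric matrices. There is an exact sequence
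$$1\to\mathbf Q\to\mathbf R\to\mathbf B\to1.$$

Embed $\mathbf S=\mathbb G_m^n\times T$ in $\mathbf R$ by $(u,t)\mapsto(u_it_i/t_j)$. It maps onto $T\subset\mathbf B$ by $(u,t)\mapsto \bar u t^2$, where $\bar u$ is the image of $u$ in $T$. The kernel $\mathbf S_0$ is the torus of matrices $(c\,t_i^{-1}t_j^{-1})$. Put
$$\Theta=\mathbf Q/\mathbf S_0,\qquad \overline{\mathbf R}=\mathbf R/\mathbf S,\qquad \overline{\mathbf B}=\mathbf B/T.$$
Then $\dim\Theta=\binom n2-n$, and we have an $S_n$-equivariant exact sequence
$$1\to\Theta\to\overline{\mathbf R}\xrightarrow{\pi}\overline{\mathbf B}\to1.$$

Let $E/F$ be étale of degree $n$. The connecting maps give homomorphisms
$$\alpha:\overline{\mathbf R}_E(F)\to H^1(F,\mathbf S_E)=\operatorname{Br}(E/F),\qquad \beta:\overline{\mathbf B}_E(F)\to H^1(F,T_E)=\operatorname{Br}(E/F).$$
They satisfy $\beta\circ\pi=2\alpha$.

**Lemma 2.** Let $z\in\overline{\mathbf B}_E(F)$ and $\alpha_0\in\operatorname{Br}(E/F)$ satisfy $2\alpha_0=\beta(z)$. Then there is $x\in\overline{\mathbf R}_E(F)$ with $\pi(x)=z$ and $\alpha(x)=\alpha_0$.

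*Proof.* The tori $\mathbf R_E$ and $\mathbf Q_E$ are quasi-trivial, so their $H^1$ vanishes. Hence $\alpha$ is onto, and we choose $x_1$ with $\alpha(x_1)=\alpha_0$. The point $z/\pi(x_1)$ is killed by $\beta$, so it lifts to $\mathbf B_E(F)$ and then to $\mathbf R_E(F)$. Multiply $x_1$ by the image of this lift. ∎

**Lemma 3.** Let $n\ge10$ be even, and let $q$ be the largest power of $2$ dividing $n$. Let $\theta\in\operatorname{Br}F(\Theta_E)$ be the value of $\alpha$ at the generic point of $\Theta_E$. Then $2\theta=0$, the index of $\theta$ divides $q$, and $F(\Theta_E)(\theta,q)$ is rational over $F$.

*Proof.* Give $V=E\oplus E$ the symplectic form
$$\omega\bigl((x,x'),(w,w')\bigr)=\operatorname{Tr}_{E/F}(xw'-x'w),$$
and let $\mathcal L$ be its Lagrangian Grassmannian. Put
$$\widetilde G=\{g\in R_{E/F}\mathrm{GL}_2:\ \det g\in\mathbb G_m\},\qquad G=\widetilde G/\mathbb G_m .$$
The group $G$ acts on $\mathcal L$, on $\mathcal C=R_{E/F}\mathbb P^1$, and on
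$$\mathcal P=\{(L,\ell)\in\mathcal L\times\mathbb P(V):\ell\subset L\}.$$

*Step 1: $G$ acts generically freely on $\mathcal L$.* Over $\overline F$, write $V=V_1\oplus\dots\oplus V_n$ as a sum of symplectic planes, and put $h=n/2\geq5$. A general Lagrangian is the graph of an anti-symplectic isomorphism
$$\phi:\bigoplus_{i\le h}V_i\to\bigoplus_{j>h}V_j,$$
with blocks $\phi_{ji}:V_i\to V_j$.

The six blocks with $i\le2$ and $h<j\le h+3$ can be prescribed arbitrarily. To see this, take any $f:V_1\oplus V_2\to V_{h+1}\oplus V_{h+2}\oplus V_{h+3}$. The alternating form $-\omega-f^*\omega$ has rank at most $4$, so it equals $f'^*\omega$ for some $f':V_1\oplus V_2\to V_{h+4}\oplus V_{h+5}$. By Witt's theorem, $(f,f')$ extends to an anti-symplectic $\phi$.

It follows, using the symmetry among the indices, that all blocks of a general $\phi$ are invertible. It also follows that the two elements
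$$\phi_{h+1,1}^{-1}\,\phi_{h+1,2}\,\phi_{j,2}^{-1}\,\phi_{j,1}\qquad(j=h+2,\ h+3)$$
generate $\operatorname{End}V_1$ for general $\phi$.

A point $(g_i)$ of $\widetilde G$, with values in any commutative algebra, stabilises the graph exactly when $g_j\phi_{ji}=\phi_{ji}g_i$ for all $i,j$. Then $g_1$ commutes with the two elements above, so it is a scalar. All the $g_i$ then equal that scalar. This proves Step 1.

Put $K=F(\mathcal L)^G$, and let $\gamma\in\operatorname{Br}K$ be the class of the generic twist of $\mathbb P(V)$. It is the obstruction to lifting the generic torsor to $\widetilde G$. The character $\det$ restricts to squaring on the central $\mathbb G_m$, so $2\gamma=0$. The variety $\mathcal P$ gives a twisted linear subspace of dimension $n-1$ in the twist of $\mathbb P(V)$. Hence
$$F(\mathcal P)^G=K(\gamma,n).$$
The index of $\gamma$ therefore divides $n$, and so it divides $q$.

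*Step 2: $F(\mathcal L\times\mathcal C)^G=F(\Theta_E)$, and $\gamma$ becomes $\theta$ over this field.* The group $G$ is transitive on $\mathcal C$. The stabiliser in $\widetilde G$ of $0\oplus E$ consists of the maps
$$(x,x')\mapsto(tx,\ ct^{-1}x'+dx),\qquad t\in E^\times,\ c\in\mathbb G_m,\ d\in E.$$
A general Lagrangian is the graph of a self-adjoint operator $y:E\to E$, which becomes a symmetric matrix when $E$ is split. The stabiliser acts by
$$y\mapsto c\,t^{-1}yt^{-1}+dt^{-1}.$$
Dividing by the unipotent radical forgets the diagonal of $y$. The remaining torus, modulo scalars, is $(\mathbf S_0)_E$. So the quotient is birational to $\Theta_E$.

The homomorphism $(t,c,d)\mapsto t$ is the identity on the central $\mathbb G_m$. Hence $\gamma$ becomes the class of the induced $T_E$-torsor, which is $\theta$.

*Step 3: $K(\gamma,n)$ is rational over $F$.* The stabiliser in $G$ of the line $\ell_0=F\cdot(0,1)$ is the group of maps
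$$(x,x')\mapsto(cx,\ x'+dx),\qquad c\in\mathbb G_m,\ d\in E.$$
It has dimension $n+1$, while $\dim G=3n$. So the orbit of $\ell_0$ is open in $\mathbb P(V)$.

Let $E_0=\ker\operatorname{Tr}_{E/F}$. Then $\ell_0^\perp/\ell_0=E_0\oplus E/F$, and $E/F=E_0^*$. A general Lagrangian containing $\ell_0$ therefore corresponds to a symmetric bilinear form $y$ on $E_0$. The stabiliser acts by $y\mapsto c^{-1}(y+\bar d)$, where $\bar d(x,w)=\operatorname{Tr}(dxw)$.

The quotient is thus the projectivisation of a nonzero $F$-vector space, namely the symmetric forms on $E_0$ modulo the forms $\bar d$. This proves Step 3.

*Conclusion.* Over $K(\gamma,q)$ the generic torsor lifts to $\widetilde G$. This group acts on $\mathcal C$ through $R_{E/F}\mathrm{GL}_2$, whose torsors are trivial. So the twist of $\mathcal C$ becomes rational over $K(\gamma,q)$. Step 2 and (2) give
$$F(\Theta_E)(\theta,q)\cong K(\gamma,q)\langle n\rangle\cong K(\gamma,n)\langle q\rangle,$$
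which is rational over $F$ by Step 3. ∎

## 4. Splitting off variables

In Sections 4 and 5, the integers $n=ab$, $q$ and $e$ are as in Theorem B. Write $n=qr$, so that $r\ge3$ is odd.

The group $N_2$ acts generically freely on $B\times\mathrm{Gr}(q,n)$. Since $\gcd(2,r)=1$, Lemma 1 shows that $N$ acts generically freely on $B^{[2]}\times\Gamma_q$.

**Proposition 4.** We have
$$Z(n)\langle e\rangle\cong k\bigl(B^{[2]}\times\Gamma_q\bigr)^N\langle s\rangle,\qquad s=\tbinom n2+2n+e-q(n-q).$$

*Proof.* The value of $s$ is forced by transcendence degrees, so it suffices to prove the relation $\succeq$.

**Case $q\le2$.** Here $e=0$ and $\dim\Gamma_q\le2n$. By (3), (1) and the no-name lemma,
$$Z(n)\cong k(R)^N\langle2n\rangle\succeq k(R\times\Gamma_q)^N\succeq k\bigl(B^{[2]}\times\Gamma_q\bigr)^N.$$

**Case $q\ge4$.** Now $n\geq12$. Let $T$ act trivially on $\overline{\mathbf R}$ and $\overline{\mathbf B}$, and put
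$$K_0=k(\overline{\mathbf R})^{S_n},\qquad K_1=k\bigl(\overline{\mathbf R}\times\mathrm{Gr}(q,n)\bigr)^N,$$
$$K_2=k\bigl(\overline{\mathbf B}\times\mathrm{Gr}(q,n)\bigr)^N=k\bigl(B\times\mathrm{Gr}(q,n)\bigr)^{N_2}.$$
Both $K_0$ and $K_2$ are subfields of $K_1$. The faithful action of $S_n$ on $\overline{\mathbf B}$ gives compatible étale algebras over all three fields, each denoted by $E$.

Let $\alpha\in\operatorname{Br}(E/K_0)$ be the class of the tautological point of $\overline{\mathbf R}_E$. Let $\beta,\delta\in\operatorname{Br}(E/K_2)$ be the classes of the generic $N_2$-torsor. Thus $\beta=\beta(z)$ for the tautological point $z\in\overline{\mathbf B}_E(K_2)$, and $K_1$ is the function field of the fibre $\pi^{-1}(z)$. Put
$$\gamma=r\alpha-\delta\in\operatorname{Br}(E/K_1),\qquad \eta=r\beta-2\delta\in\operatorname{Br}(E/K_2).$$
Both classes are killed by $q$, so both have index dividing $q$. Over $K_1$ we have $\beta=2\alpha$, and hence $\eta=2\gamma$.

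*Step 1: $Z(n)\langle e\rangle\cong K_1(\gamma,q^2)$.* The map $\mathbf R/T\to\overline{\mathbf R}$ is a torsor under the permutation torus $\mathbb G_m^n$. By (3) and Hilbert 90, $Z(n)\cong K_0\langle3n\rangle$. Hence
$$Z(n)\langle e\rangle\cong K_0\langle(q-1)n\rangle.$$

The class $-r\alpha$ has index dividing $q$, so it is the class of a $\mathrm{PGL}_q$-torsor $\mathcal I$ over $K_0$. Let $X$ be the twist of $R_{E/K_0}\mathbb P^{q-1}$ by $\mathcal I$. Since $E$ splits $\alpha$, the variety $X$ is $K_0$-rational of dimension $(q-1)n$.

By (4), the invariant field of $R_{E/K_0}\mathbb P^{q-1}$ under $\mathrm{PGL}_q$ is $K_1$, and the generic torsor $\mathcal I'$ has class $-\delta$. The twist $X$ maps rationally to the same quotient, with generic fibre $\operatorname{Isom}(\mathcal I,\mathcal I')$. This fibre is a two-sided twist of $\mathrm{PGL}_q\subset\mathbb P(M_q)$. It is therefore open in the Severi–Brauer variety of dimension $q^2-1$ and class $r\alpha-\delta=\gamma$. So
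$$K_0\langle(q-1)n\rangle\cong K_0(X)\cong K_1(\gamma,q^2).$$

*Step 2: $K_1(\eta,q)(\gamma,q)$ is rational over $F=K_2(\eta,q)$.* Write $r=2c+1$ and put $\alpha_0=\delta-c\beta$. Over $F$ we have $r\beta=2\delta$, and therefore
$$2\alpha_0=\beta,\qquad r\alpha_0=\delta.$$
By Lemma 2, the fibre $\pi^{-1}(z)$ has an $F$-point $x$ of class $\alpha_0$. Translation by $x$ identifies this fibre over $F$ with $\Theta_E$, so $K_1(\eta,q)\cong F(\Theta_E)$. Under this identification $\alpha=\alpha_0+\theta$, and so $\gamma=r\theta=\theta$. Lemma 3 gives
$$K_1(\eta,q)(\gamma,q)\cong F\bigl\langle\tbinom n2-n+q-1\bigr\rangle.$$

*Step 3.* The class $\eta=2\gamma$ is split by $K_1(\gamma,q)$. Using (2) twice, we get
$$
\begin{aligned}
Z(n)\langle e\rangle&\cong K_1(\gamma,q)\langle q^2-q\rangle\\
&\cong K_1(\gamma,q)(\eta,q)\langle(q-1)^2\rangle\\
&\cong K_2(\eta,q)\bigl\langle\tbinom n2-n+q^2-q\bigr\rangle\\
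&\cong K_2(\eta,n)\bigl\langle\tbinom n2-2n+q^2\bigr\rangle .
\end{aligned}
$$
Finally, $K_2(\eta,n)\cong k(B^{[2]}\times\Gamma_q)^N$ by Lemma 1 with $(i,j)=(2,r)$. ∎

## 5. Proof of Theorem B

We show that both fields in Theorem B are rational over
$$C=k\bigl(\mathfrak t\times\mathrm{Gr}(a,n)\times\mathrm{Gr}(b,n)\bigr)^{N_2},$$
after adjoining the $e$ variables. Here the two copies of $T$ act on the two Grassmannians. The action of $N_2$ is generically free.

**Proposition 5.** $Z(n)\langle e\rangle\succeq C$.

*Proof.* Put $Y=\mathfrak t\times\Gamma_a\times\Gamma_b$. The classes of the generic torsor over $C$ satisfy $a\alpha_1=b\alpha_2=0$, by §2.4. Apply Lemma 1 with $Y_1=\mathfrak t\times\mathrm{Gr}(a,n)$, $Y_2=\mathrm{Gr}(b,n)$ and $(i,j)=(b,a)$. It shows that $N$ acts generically freely on $Y$ and that
$$k(Y)^N\cong C(a\alpha_1-b\alpha_2,n)=C\langle n-1\rangle.$$

If $q\in\{a,b\}$, let $Y'$ be $Y$ with the factor $\Gamma_q$ omitted. Otherwise let $Y'=Y$. We claim that $\dim Y'\le s$, with $s$ as in Proposition 4. Note that
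$$s\ge\tbinom n2\ \text{ if } q\le2,\qquad s\ge\tbinom n2-2n\ \text{ if } q\ge4.$$

* Suppose $q=2\in\{a,b\}$. Then $\dim Y'=n+n^2/4\le\binom n2$, since $n\ge6$.
* Suppose $q\ge4$ and $q\in\{a,b\}$. Then $\dim Y'\le n+3n^2/16\le\binom n2-2n$, since $n\ge12$.
* Suppose $q\notin\{a,b\}$. Then $\min(a,b)\ge3$ and $\max(a,b)\ge5$, so
$$\dim Y'\le n+\bigl(\tfrac29+\tfrac4{25}\bigr)n^2<n+\tfrac25n^2.$$
The right side is at most $\binom n2$ because $n\ge15$. If $q\ge4$, then $n\ge60$, and it is at most $\binom n2-2n$.

This proves the claim. All the factors involved are twist-rational, and $N$ acts generically freely on both $B^{[2]}\times\Gamma_q$ and $Y$. Proposition 4 and two applications of (1) give
$$Z(n)\langle e\rangle\succeq k\bigl(B^{[2]}\times\Gamma_q\times Y'\bigr)^N\succeq k(Y)^N\succeq C.\qquad ∎$$

Let $H=\mathrm{PGL}_a\times\mathrm{PGL}_b$ act on $M_n=M_a\otimes M_b$ and on $W=M_a\times\mathbb P(M_b)$. Put
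$$D=k(M_n\times W)^H.$$

**Proposition 6.** We have $D\cong(Z(a)\cdot Z(b))\langle n^2-a^2-b^2-1\rangle$ and $D\succeq C$.

*Proof.* Identify $\mathbb P(M_b)$ birationally with the matrices of trace one. Two general such matrices generate $M_b$, so $H$ acts generically freely on $W\times W$.

The partial traces $P\otimes Q\mapsto(\operatorname{tr}(Q)P,\operatorname{tr}(P)Q)$ define an equivariant linear surjection
$$M_n\to\{(P,Q)\in M_a\times M_b:\operatorname{tr}P=\operatorname{tr}Q\}.$$
Its kernel has dimension $(a^2-1)(b^2-1)$, and its target is equivariantly birational to $W$. By the no-name lemma,
$$D\cong k(W^2)^H\langle(a^2-1)(b^2-1)\rangle,\qquad Z(a)\cdot Z(b)\cong k(W^2)^H\langle2\rangle.$$
This proves the first assertion.

For an $H$-variety $X$, put
$$\Phi(X)=k(\mathfrak t\times X^n\times W)^{H\times S_n}.$$
Describing a general matrix by its eigenvalues and eigenlines gives $D=\Phi(\mathbb P(k^a\otimes k^b))$. By (4), $C$ is the invariant field of the generically free action of $H\times S_n$ on $\mathfrak t\times(\mathbb P^{a-1}\times\mathbb P^{b-1})^n$. Since $W$ is twist-rational,
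$$\Phi(\mathbb P^{a-1}\times\mathbb P^{b-1})\succeq C.$$
It remains to compare these two values of $\Phi$.

Let $W_0\subset W$ be the subvariety where both matrices are diagonal, and put $F=k(\mathfrak t\times W_0)^{S_n\times S_a\times S_b}$. This infinite field carries étale algebras $E,A,A'$ of degrees $n,a,b$. Put $S=T_A\times T_{A'}$. Diagonalising the two matrices in $W$ gives
$$\Phi(X)=F\bigl(R_{E/F}(X'\times_FE)\bigr)^{S}, \tag{5}$$
where $X'$ is the twist of $X$ by $(A,A')$. For our two choices of $X$, the variety $X'$ contains $T_{A\otimes A'}$, respectively $S$, as a dense open subset on which $S$ acts by translation.

There is an exact sequence
$$1\to S\to T_{A\otimes A'}\to T_A\otimes T_{A'}\to1. \tag{6}$$
On characters, the first map sends an integer $a\times b$ matrix of total sum zero to its row sums and column sums. The tensor product of tori is taken on character lattices, as in [FHY].

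The generic fibre of (6) is an $S$-torsor, given by two Brauer classes $\xi,\xi'$ with $a\xi=b\xi'=0$. It induces the trivial $T_{A\otimes A'}$-torsor, so $\xi+\xi'=0$. Since $a$ and $b$ are coprime, $\xi=\xi'=0$.

Klyachko's theorem states that the torus $T_A\otimes T_{A'}$ is rational whenever $A,A'$ are étale algebras of coprime degrees over an infinite field; see [FvG, Theorem 2.1] or [Vo, §6.3]. Hence there is an $S$-equivariant birational equivalence
$$T_{A\otimes A'}\sim S\times\mathbb A^{(a-1)(b-1)},$$
with trivial action on the affine space. Substituting in (5) gives
$$D\cong\Phi(\mathbb P^{a-1}\times\mathbb P^{b-1})\langle n(a-1)(b-1)\rangle\succeq C.\qquad ∎$$

By Propositions 5 and 6, both $Z(n)\langle e\rangle$ and $D\langle e\rangle$ are isomorphic to purely transcendental extensions of $C$. Both have transcendence degree $n^2+1+e$ over $k$, so they are isomorphic. This proves Theorem B. ∎

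## 6. Proof of Theorem C

Let $p\in\{5,7\}$, $G=S_p$ and $F=k(\mathfrak t)^G$. For a $G$-lattice $M$, let $T(M)$ be the $F$-torus split by $k(\mathfrak t)$ with character lattice $M$.

Following [FHY], the *permutation order* of $M$ is the least $d\geq1$ such that $d\cdot\mathrm{id}_M$ factors through a permutation lattice. It divides every integer with this property. In particular it divides the order of any finite group through which the action factors. Such factorisations persist under induction, under tensoring with a permutation lattice, and under passing to a direct summand.

**Lemma 7.** Let $0\to M_1\to M_2\to M_3\to0$ be an exact sequence of $G$-lattices. If the order of its extension class is coprime to the permutation order of $M_3$, then $T(M_2)\sim T(M_1)\times T(M_3)$.

*Proof.* The generic fibre of $T(M_2)\to T(M_1)$ is a $T(M_3)$-torsor. Its class is additive in the extension class, so it is killed by the order of the extension. By Hilbert 90 it is also killed by the permutation order of $M_3$. Hence it is trivial. ∎

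Let $U$ be the natural permutation lattice of $G$. Let $I$ be its augmentation kernel, and $J$ the quotient of $U$ by the sum of its basis vectors. Both $I$ and $J$ have permutation order dividing $p$.

Let $\Pi$ be the permutation lattice on ordered pairs of distinct indices, and define $\Omega$ by
$$0\to\Omega\to\Pi\to I\to0,\qquad (i,j)\mapsto e_i-e_j. \tag{7}$$
The map $e_i\mapsto\sum_{j\neq i}(i,j)$, restricted to $I$, lifts $p\cdot\mathrm{id}_I$. So $p$ kills the class of (7). By (3),
$$Z(p)\cong F(T(\Omega))\langle p\rangle.$$

As in [Ben], we induce from the Sylow normaliser $G_0=\mathbb F_p\rtimes\mathbb F_p^\times$. Its index $w=(p-2)!$ is prime to $p$.

### 6.1. Two sequences of $G_0$-lattices

Write $U=\mathbb Z[x]/(x^p-1)$. The element $1\in\mathbb F_p$ acts by multiplication by $x$, and $c\in\mathbb F_p^\times$ acts by $x\mapsto x^c$. Then $J$ is the ring $\mathbb Z[\zeta_p]$, and $I$ is a free $J$-module of rank one.

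Let $\Lambda=\mathbb Z[\zeta]$, where $\zeta$ is a primitive $(p-1)$-th root of unity. This is a principal ideal domain of rank two over $\mathbb Z$. Take $g=2$ if $p=5$ and $g=3$ if $p=7$. Let $G_0$ act on $\Lambda$ through $\mathbb F_p^\times=\langle g\rangle$, with $g$ acting as $\zeta$.

Define a linear form $\ell:\Lambda\to\mathbb Z$ by $\ell(1)=1$, with $\ell(\zeta^{-1})=0$ if $p=5$ and $\ell(\zeta^{-1})=1$ if $p=7$. The map
$$\varphi:\Lambda\to I,\qquad\varphi(\lambda)=\sum_{i=0}^{p-2}\ell(\zeta^{-i}\lambda)\,x^{g^i}$$
is $\mathbb F_p^\times$-equivariant, and
$$\varphi(1)=\begin{cases}x-x^{-1}&(p=5),\\ x+x^3-x^6-x^4=(x^2-x^{-2})(x+x^{-1})&(p=7).\end{cases}$$
In both cases $\varphi(1)$ generates the $J$-module $I$, since $x+x^{-1}$ is a unit of $J$.

Put $M=\Lambda\otimes U$. The map $\lambda\otimes f\mapsto\varphi(\lambda)f$ gives an exact sequence of $G_0$-lattices
$$0\to M'\to M\to I\to0. \tag{8}$$

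Write $\varphi(\zeta)=u\varphi(1)$ with $u\in J$. For $h_1,h_2\in I$, the element $1\otimes h_1+\zeta\otimes h_2$ lies in $M'$ exactly when $h_1=-uh_2$. So $M'\cap(\Lambda\otimes I)$ is the free $J$-module on
$$\kappa=1\otimes\varphi(\zeta)-\zeta\otimes\varphi(1).$$
Multiplication by $\zeta$ has determinant $1$ on $\Lambda$, so $g$ fixes $\kappa$. Hence $J\kappa\cong J$ as a $G_0$-lattice.

The quotient $M'/J\kappa$ has rank two and embeds in $M/(\Lambda\otimes I)=\Lambda$. It is thus a nonzero ideal of $\Lambda$, and so is isomorphic to $\Lambda$. We obtain
$$0\to J\to M'\to\Lambda\to0. \tag{9}$$

Both $I$ and $J$ are free over $\mathbb Z[\mathbb F_p^\times]$. So (8) and (9) split over this subgroup of index $p$, and their classes are killed by $p$.

### 6.2. Induction to $G$

Let a tilde denote induction from $G_0$ to $G$. Put $P=\mathbb Z[G/G_0]$, and let $P_0$ be its augmentation kernel. Then $\widetilde I=I\otimes P$ and $\widetilde J=J\otimes P$. The integer $w$ kills the class of $0\to P_0\to P\to\mathbb Z\to0$, and the permutation order of $P_0$ divides $w$.

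We have $\widetilde M=\operatorname{Ind}_{\mathbb F_p^\times}^G\Lambda$. So $\widetilde M$ and $\widetilde\Lambda$ have permutation order dividing $p-1$. Their tori are Weil restrictions of two-dimensional tori, and all two-dimensional tori are rational [Vo, §4.9]. Thus
$$T(\widetilde M)\sim\mathbb A^{2pw},\qquad T(\widetilde\Lambda)\sim\mathbb A^{2w}.$$

The Sylow subgroup $\mathbb F_p$ has exactly one fixed point on $G/G_0$. Hence $P_0$ is free over $\mathbb Z[\mathbb F_p]$. Consider the sequences
$$0\to I\otimes P_0\to U\otimes P_0\to P_0\to0,\qquad 0\to P_0\to U\otimes P_0\to J\otimes P_0\to0.$$
They split over $\mathbb F_p$, whose index in $G$ is prime to $p$. Their classes are also killed by $p$. So they split over $G$.

The torus $T(P_0)$ is open in $\mathbb P^{w-1}$, and $T(U\otimes P_0)$ is a Weil restriction of a base change of it. Both are therefore rational. It follows that
$$T(I\otimes P_0)\times\mathbb A^{w-1}\quad\text{and}\quad T(J\otimes P_0)\times\mathbb A^{w-1}\quad\text{are rational over }F. \tag{10}$$
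The splitting also shows that the permutation order of $I\otimes P_0$ divides $w$.

Let $M''$ be the kernel of the surjection $\widetilde M\to I\otimes P\to I$, and let $L=\widetilde M\times_I\Pi$. Lemma 7 applies to each of the following sequences.

| Exact sequence | Class killed by | Permutation order of the quotient divides |
|---|---|---|
| $0\to\Omega\to L\to\widetilde M\to0$ | $p$ | $p-1$ |
| $0\to M''\to L\to\Pi\to0$ | $p!$ | $1$ |
| $0\to\widetilde{M'}\to M''\to I\otimes P_0\to0$ | $p$ | $w$ |
| $0\to J\otimes P\to\widetilde{M'}\to\widetilde\Lambda\to0$ | $p$ | $p-1$ |
| $0\to J\otimes P_0\to J\otimes P\to J\to0$ | $w$ | $p$ |

The first row is a pullback of (7). The third is a pullback of the sequence induced from (8), and the fourth is induced from (9). Combining the five rows gives
$$T(\Omega)\times T(\widetilde M)\sim T(J)\times T(\Pi)\times T(\widetilde\Lambda)\times T(I\otimes P_0)\times T(J\otimes P_0).$$
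The torus $T(\Pi)$ is rational. By (10), so is the product of the last three factors. Hence
$$Z(p)\langle2pw-p\rangle\cong F(T(\Omega))\langle2pw\rangle\succeq F(T(J)).$$

Finally, $F(T(J))=k(\mathfrak t\times X)^{S_p}$, where $X=\{y\in\mathbb G_m^p: y_1\cdots y_p=1\}$. By (1), this field is rational over $k(X)^{S_p}$. The latter is freely generated by the first $p-1$ elementary symmetric functions of the $y_i$.

So $Z(p)\langle2pw-p\rangle$ is rational over $k$. The number $2pw-p$ equals $55$ for $p=5$ and $1673$ for $p=7$. ∎

## 7. Proof of Theorem A

No divisor of $420$ is divisible by $8$, so Theorem B applies without extra variables. The fields $Z(2)$, $Z(3)$ and $Z(4)$ are rational [Pr, F1, F2].

**Degrees $6$ and $12$.** Theorem B gives
$$Z(6)\cong(Z(2)\cdot Z(3))\langle22\rangle,\qquad Z(12)\cong(Z(3)\cdot Z(4))\langle118\rangle.$$
Both fields are rational.

**Degrees $10,15,20,30,60$.** Here $n=5d$ with $d\in\{2,3,4,6,12\}$, and $Z(d)$ is rational. By Theorem B, $Z(n)\cong Z(5)\langle n^2-25\rangle$. Since $n^2-25\ge75>55$, this field is rational by Theorem C.

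**Degrees $42,70,84,105,140,210,420$.** Here $n=7d$ with $d\in\{6,10,12,15,20,30,60\}$, and $Z(d)$ has just been shown to be rational. By Theorem B, $Z(n)\cong Z(7)\langle n^2-49\rangle$. Since $n^2-49\ge1715>1673$, this field is rational by Theorem C. ∎

For the remaining degrees $n=7,14,21,28,35$, Theorems B and C give $Z(n)\cong Z(7)\langle n^2-49\rangle$. In these degrees the invariant field of $m$ matrices is therefore rational as soon as $(m-1)n^2\ge1722$.
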